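\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,cite}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{condition}{Condition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[2]{\langle #1,\,#2\rangle_z}

\title{Long-time tails of averaged parabolic Green's functions on percolation clusters}
\author{Claude}
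\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study continuous-time random walks on supercritical bond and site percolation clusters in $\bbZ^d$, $d\ge2$, and among i.i.d.\ uniformly elliptic conductances. We expand the Fourier transform of the averaged Green function on the diffusive scale up to and including the order $t^{-d/2}$. This is the first order at which the expansion ceases to have the classical form. It follows that the velocity autocorrelation function is asymptotic to a strictly negative multiple of $t^{-d/2-1}$, that every even cumulant has an explicit long-time tail, and that the Burnett coefficient of order $2n$ exists if and only if $2n<d+2$. This proves the tails predicted by mode-coupling theory in the 1980s, at all densities above the percolation threshold.
\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the large-time behavior of the heat kernel of a random subgraph of $\bbZ^d$, averaged over the subgraph. The main example is the random walk on a supercritical percolation cluster, known in physics as the ant in the labyrinth or the lattice Lorentz gas.

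Let $d\ge2$, let $a(xy)\ge0$ be random conductances on the edges of $\bbZ^d$, and let $\cC$ be the infinite cluster formed by the edges of positive conductance. The heat equation reads
\begin{equation}\label{eqHeat}
\dot u(t,x)=Lu(t,x):=\frac1{w(x)}\sum_{y\sim x}a(xy)\big(u(t,y)-u(t,x)\big),\quad x\in\cC,\ t>0,
\end{equation}
where either $w\equiv1$ (variable speed) or $w(x)=\sum_{y}a(xy)$ (constant speed). The conductances are i.i.d.\ with values in $\{0\}\cup[a_0,1]$, or they come from Bernoulli site percolation (see Section~\ref{secGreen} for the exact assumptions). Let $X_t$ be the walk generated by $L$, started at the origin in a stationary environment. The Fourier transform of the {\it averaged Green function} is
$$
F(t,\xi):=\bbE_0E_0\,e^{i\xi\cdot X_t},
$$
where $E_0$ averages over the walk and $\bbE_0$ over the environment. For a fixed unit vector $e$, let $\kappa_j(t)$ be the $j$th cumulant of $e\cdot X_t$ under the averaged law. One calls $\ddot\kappa_2(t)/2$ the {\it velocity autocorrelation function}. The limit of $\kappa_{2n}(t)/((2n)!\,t)$ as $t\to\infty$, if finite, is the {\it Burnett coefficient} of order $2n$. For $n=1$ it is the diffusion coefficient $D$.

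For constant coefficients, $\ln F(t,\xi)=-tA(\xi)$, where $A$ is the symbol of $-L$, and all cumulants are linear in $t$. Gurevich~\cite{Gur} derives expansions of such Green functions to every order by putting $\xi=k/\sqrt t$ and expanding the exponent. He then obtains further expansions by integrating in time and identifying the constants of integration afterwards. In a random medium, a different behavior is expected. The mode-coupling theory of Ernst, Machta, Dorfman, and van Beijeren~\cite{EMDB}, which followed~\cite{EW}, predicts the {\it long-time tails}
\begin{equation}\label{eqPrediction}
\ddot\kappa_2(t)\sim-\,{\rm const}\cdot t^{-d/2-1},\qquad \ddot\kappa_4(t)\sim{\rm const}\cdot t^{-d/2}.
\end{equation}
For percolation, the first of them was derived by a low-density expansion in~\cite{NVE} and studied numerically in~\cite{Fre}.

Rigorous results for percolation clusters include invariance principles~\cite{DFGW,BB}, Gaussian bounds~\cite{Bar}, a local limit theorem~\cite{BH}, and quantitative homogenization~\cite{AD,Dar}. The sharpest heat kernel estimate we know is that of Dario and Gu~\cite{DG}. It has relative error $t^{-1/2+\ep}$, whereas~\eqref{eqPrediction} concerns the relative order $t^{-d/2}$. For uniformly elliptic conductances, Gloria, Neukamm, and Otto~\cite{GNO}, improving on~\cite{Mou}, proved a decay estimate that gives the upper bound $|\ddot\kappa_2(t)|\le Ct^{-d/2-1}$; see~\cite{GiM} for some degenerate environments. Higher-order results on averaged Green's functions are available for the stationary equation with small ellipticity contrast~\cite{KiL,KeL,DLP}. We are not aware of a proof of~\eqref{eqPrediction} in the literature for any of our models.

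We prove that, for some $\delta>0$ and every $K>0$,
\begin{equation}\label{eqMainIntro}
\frac{\partial^2\ln F(t,\xi)}{\partial t^2}=\frac{\Phi(Dt|\xi|^2)}{t^2(4\pi Dt)^{d/2}}+O\big(t^{-d/2-2-\delta}\big),\qquad t\ge2,\ \ t|\xi|^2\le K,
\end{equation}
where
\begin{equation}\label{eqPhi}
\Phi(y):=\Big(\frac{Q_c}2\,y+Q_my^2\Big)e^y=\sum_{n\ge1}\Phi_ny^n,\qquad \Phi_n=\frac{Q_c/2+(n-1)Q_m}{(n-1)!}.
\end{equation}
The constants $Q_c>0$ and $Q_m\ge0$ are given by~\eqref{eqQ}. They measure the fluctuations of the conductivity and of the mass of the cluster, as anticipated in~\cite{EMDB}. Formula~\eqref{eqMainIntro} may be differentiated in $\xi$ any number of times (Theorem~\ref{thMain}). Hence, for every $n\ge1$,
\begin{equation}\label{eqCumulants}
\ddot\kappa_{2n}(t)=(-1)^n\frac{(2n)!\,\Phi_nD^n}{(4\pi D)^{d/2}}\;t^{n-2-d/2}\big(1+O(t^{-\delta})\big).
\end{equation}
The cases $n=1,2$ are~\eqref{eqPrediction}. Since no $\Phi_n$ vanishes, the Burnett coefficient of order $2n$ exists exactly when $2n<d+2$ (Corollary~\ref{corBurnett}). Two integrations in time turn~\eqref{eqMainIntro} into an expansion of $\ln F$ with error $O(t^{-d/2-\delta})$ (Theorem~\ref{thExpansion}). These statements concern the Fourier transform and the moments. We do not claim an expansion that is pointwise in $x$, and we do not optimize~$\delta$.

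In place of the symbol used in~\cite{Gur}, we work with the time-dependent quantity $\lambda(t,\xi)=-\partial_t\ln F(t,\xi)$. In Section~\ref{secGreen}, we use reversibility to write $\dot\lambda$ in terms of the mean square of $\dot u+\lambda u$, where $u$ solves~\eqref{eqHeat} with initial data $e^{i\xi\cdot x}$. The local oscillations of $u$ cancel in this combination, so correctors of higher order are never needed. In Section~\ref{secDecay}, we find its decay rate. The combination of Duhamel's formula with a concentration inequality used there comes from~\cite{GNO}. Extension of functions from the cluster to $\bbZ^d$ and resampling of the cluster were used in~\cite{AD,Dar}. Section~\ref{secPrelim} contains first-order asymptotics of the Green function in a fixed environment. For the bond model, results of this kind are known~\cite{DG}; we derive the form we need from Section~\ref{secDecay}. The main theorems are proved in Section~\ref{secMain}. There we compute a variance by inserting correctors into the response to a local change of the medium, as in~\cite{MO,GuM}, and by using lexicographic martingale differences, as in~\cite{BSW}. Section~\ref{secExample} treats the mean square displacement and the planar case. The inequality $Q_c>0$ is proved in Appendix~\ref{appPositive}.

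We end with notation. Vertices are denoted by $x,y$ and edges by $b$. An edge is identified with its midpoint, and $b_k:=\{0,e_k\}$. For $b=\{x,x+e_k\}$, we put $\nabla f(b):=f(x+e_k)-f(x)$, and $\nabla^*$ is the adjoint of $\nabla$. The gradient of a function on $\bbR^d$ is denoted by $\partial$. The norm in $L^q(\bbP)$ is $\|\cdot\|_q$. Constants $C$ may depend on the model, on $K$, and on the orders of moments and derivatives. The exponent $\delta\in(0,1/2)$ depends only on the model and may decrease from line to line. A term $O(t^{-\infty})$ is $O(t^{-n})$ for every $n$. Finally,
$$
\gamma:=d/4+1/2\ge1.
$$

\section{Quenched and averaged Green's functions}\label{secGreen}

\subsection{Quenched Green function}

Let $\omega=(\omega_z)_{z\in I}$ be i.i.d.\ random variables that are not almost surely constant. The following condition is in force in the whole paper.

\begin{condition}\label{condModel}
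One of the following holds.
\begin{enumerate}
\item[{\rm(B)}] $I$ is the set of edges, $a(b)=\omega_b\in\{0\}\cup[a_0,1]$ with $a_0>0$, and $\bbP(\omega_b>0)$ exceeds the critical probability of bond percolation $($the value $1$ is allowed\/$)$.
\item[{\rm(S)}] $I=\bbZ^d$, $\omega_x\in\{0,1\}$, $a(xy)=\omega_x\omega_y$, and $\bbP(\omega_x=1)$ exceeds the critical probability of site percolation.
\end{enumerate}
\end{condition}

Almost surely, there is a unique infinite cluster $\cC$. Let $\tau_x$ be the shifts of $\omega$, and put
$$
m(x):=w(x){\bf 1}_{x\in\cC},\quad c(b):=a(b){\bf 1}_{b\subset\cC},\quad \theta:=\bbE\, m(0),\quad \bbE_0[\,\cdot\,]:=\theta^{-1}\bbE[m(0)\,\cdot\,].
$$
The nonzero values of $m$ and $c$ lie between two positive constants. Equation~\eqref{eqHeat} is equivalent to
\begin{equation}\label{eqDivForm}
m\dot u+\nabla^*(c\nabla u)=0\quad\text{on }\bbZ^d,
\end{equation}
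whatever values are given to $u$ outside $\cC$.

\begin{definition}
The {\em quenched Green function} is the symmetric kernel $p(t,x,y):=P_x(X_t=y)/m(y)$, $x,y\in\cC$.
\end{definition}

Let $[x]$ be the point of $\cC$ nearest to $x$, ties being broken lexicographically. {\it We extend all solutions of~\eqref{eqHeat}, including $p$, to $\bbZ^d$ by the rule $f(x):=f([x])$.} We use the following known facts about percolation.

\begin{proposition}\label{propKnown}
There are a constant $C$ and a random variable $\cR\ge1$ with finite moments of all orders such that, almost surely:
\begin{enumerate}
\item $|[0]|\le\cR$, and the cluster of $0$ is infinite or has diameter at most $\cR$;
\item the graph distance in $\cC$ from $[0]$ to any $x\in\cC$ is at most $C\max(\cR,|x|)$;
\item $p(t,[0],[0])\le Ct^{-d/2}$ for $t\ge\cR$;
\item if $R\ge\cR$ and $U_R$ is the ball of radius $R$ about $[0]$ in the graph distance, then every nonnegative function $f$ that solves~\eqref{eqHeat} in $(0,R^2]\times U_R$ satisfies
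$$
\sup_{[R^2/4,R^2/2]\times U_{R/2}}f\le C\inf_{[3R^2/4,R^2]\times U_{R/2}}f.
$$
\end{enumerate}
\end{proposition}

For items 1 and 2, see~\cite{Gri,AP,DRS}. Items 3 and 4 are in~\cite[Theorems~1 and~3]{Bar}, where they are stated for the constant-speed walk on Bernoulli bond clusters. They are deduced from volume bounds and weak Poincar\'e inequalities for large balls. These properties persist when edge and vertex weights are multiplied by factors bounded above and below, which covers case (B) for both speeds (cf.~\cite{BH,DG}). In case (S), they are proved in~\cite{Sap}. The references treat a fixed center $x\in\cC$, with a scale $\cR_x$ whose tail decays faster than any power. Item 1 and a union bound allow one to take $x=[0]$.

Iterating item 4 gives the usual decay of the oscillation of a bounded solution. Taking the supremum over initial data bounded by $1$, we obtain $\alpha\in(0,1/2]$ such that
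\begin{equation}\label{eqHolder}
\sum_ym(y)\,|p(s,0,y)-p(s,x,y)|\le C\left(\frac{\max(\cR,|x|)^2}{s}\right)^{\alpha},\quad x\in\cC,\ s>0.
\end{equation}

\subsection{Averaged Green function}

From now on, $u$ denotes the particular solution
$$
u(t,x)=u_\xi(t,x):=E_{[x]}\,e^{i\xi\cdot X_t},\qquad \xi\in\bbR^d.
$$
It satisfies $u(t,x;\omega)=e^{i\xi\cdot x}u(t,0;\tau_x\omega)$, $|u|\le1$, and $|\dot u|\le C|\xi|$.

\begin{definition}
The {\em averaged Green function} is $\bbE_0P_0(X_t=x)$. Its Fourier transform is $F(t,\xi)=\bbE_0u_\xi(t,0)$, and its {\em symbol at time $t$} is $\lambda(t,\xi):=-\partial_t\ln F(t,\xi)$. We often omit $\xi$.
\end{definition}

\begin{lemma}\label{lSymbol}
\begin{enumerate}
\item $F$ is positive and even in $\xi$, $\lambda$ is nonincreasing in $t$, and $0\le\lambda\le C|\xi|^2$. Moreover,
\begin{align}
-\dot F(2t)&=\theta^{-1}\sum_{k=1}^d\bbE\big[c(b_k)|\nabla u(t,b_k)|^2\big],\label{eqEnergy}\\
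F(2t)\,(\partial_t^2\ln F)(2t)&=\min_{\mu\in\bbR}\bbE_0|\dot u(t,0)+\mu u(t,0)|^2,\label{eqKey}
\end{align}
and the minimum is attained at $\mu=\lambda(2t)$.
\item For all $j$ and all multi-indices $\nu$, we have $|\partial_t^j\partial_\xi^\nu F|\le Ct^{|\nu|/2-j}$ for $t\ge1$.
\item For $x,y\in\cC$ and $t\ge0$,
\begin{equation}\label{eqDavies}
p(t,x,y)+|\dot p(t,x,y)|\le Ce^{-|x-y|/\sqrt{1+t}}.
\end{equation}
\end{enumerate}
\end{lemma}
\proof For $\zeta=\xi+i\eta$, define a bounded operator on $L^2(\bbP_0)$ by
$$
L_\zeta f:=w(0)^{-1}\sum_{y\sim0}a(0y)\big(e^{i\zeta\cdot y}f\circ\tau_y-f\big).
$$
Then $u_\xi(t,0)=e^{tL_\xi}1$. With $f_k:=e^{i\xi_k}f\circ\tau_{e_k}$, stationarity gives
\begin{equation}\label{eqForm}
-\bbE_0[\bar fL_\zeta f]=\theta^{-1}\sum_k\bbE\big[c(b_k)(e^{-\eta_k}f_k-f)(e^{\eta_k}\bar f_k-\bar f)\big].
\end{equation}
Thus $-L_\xi$ is self-adjoint and nonnegative, and $F(\cdot,\xi)$ is the Laplace transform of a probability measure on $[0,\infty)$. So $F$ is positive, nonincreasing, and log-convex in $t$. Being real, it is even in $\xi$. Formula~\eqref{eqForm} yields $\lambda(0)\le C|\xi|^2$ and~\eqref{eqEnergy}. The expectation in~\eqref{eqKey} equals $(\ddot F+2\mu\dot F+\mu^2F)(2t)$, and minimizing it proves item~1.

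For the rest, we use Davies' method~\cite{Dav}. If $|\eta|\le1$, the product of the two parentheses in~\eqref{eqForm} equals
$$
|f_k-f|^2-2(\cosh\eta_k-1)\,{\rm Re}(f_k\bar f)+2i\sinh\eta_k\,{\rm Im}\big((f_k-f)\bar f\big).
$$
The last two terms are together at most $\frac12|f_k-f|^2+C|\eta|^2(|f|^2+|f_k|^2)$ in modulus. Hence, for large $C$, the numerical range of $C|\eta|^2-L_\zeta$ lies in the sector of half-angle $\pi/6$ about the positive axis, and
$$
\|e^{tL_\zeta}\|\le e^{C|t||\eta|^2},\qquad|\arg t|\le\pi/3.
$$
Cauchy's estimates now give item 2. The same computation on $\ell^2(\cC,m)$ bounds the norm of $e^{\eta\cdot x}e^{tL}e^{-\eta\cdot x}$ by $e^{Ct|\eta|^2}$. Taking $\eta$ parallel to $x-y$ with $|\eta|=(1+t)^{-1/2}$ and using $\dot p=Lp$, we get item~3.
\endproof

\subsection{Resampling}

Let $\omega'$ be an independent copy of $\omega$. Let $\omega^z$ be $\omega$ with $\omega_z$ replaced by $\omega'_z$. A superscript $z$ means that an object is computed in the environment $\omega^z$; this includes the extension from $\cC^z$ to $\bbZ^d$. We order $I$ lexicographically and set $\cF_z:=\sigma(\omega_{z'}:z'\le z)$. For a bounded function $V$ of $\omega$ and $q\ge2$,
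\begin{align}
\|V-\bbE V\|_q&\le C_q\Big\|\Big(\sum_z|V-V^z|^2\Big)^{1/2}\Big\|_q,\label{eqES}\\
\bbE|V-\bbE V|^2&=\sum_z\bbE\big|\bbE[V-V^z\,|\,\cF_z]\big|^2.\label{eqMart}
\end{align}
For finitely many variables, \eqref{eqES} follows from~\cite[Theorem~2]{BBLM} and Jensen's inequality. The general case follows by conditioning on finite sets of variables. To see~\eqref{eqMart}, take the Hoeffding decomposition $V=\sum_SV_S$ over finite sets $S\subset I$ and note that $\bbE[V-V^z|\cF_z]=\sum_{\max S=z}V_S$.

Call an edge {\it attached} to $z$ if it equals $z$ in case (B) or contains $z$ in case (S). If $x\in\cC\setminus\cC^z$, then the $\omega^z$-cluster of $x$ is finite and touches an edge attached to $z$. The same holds with the two environments exchanged. Therefore,
\begin{equation}\label{eqSupport}
\text{$m-m^z$ and $c-c^z$ vanish at distance greater than $\cR_z^*+2$ from $z$,}
\end{equation}
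where $\cR_z^*$ is the maximum of $\cR(\tau_x\omega)$ and $\cR(\tau_x\omega^z)$ over $|x-z|\le1$. For functions on vertices and on edges, respectively, we put
$$
\br fh:=\sum_y(m-m^z)(y)f(y)h(y),\qquad \br fh:=\sum_b(c-c^z)(b)f(b)h(b).
$$

\section{Decay of the function $\dot u+\lambda u$}\label{secDecay}

\subsection{Formulation of the result}

Fix $K>0$. Unless stated otherwise, $t\ge2$, $t|\xi|^2\le K$, and $0\le s\le t$. In this range, $|\xi|\le Ct^{-1/2}$, $t\lambda(s)\le C$, and $F(s)\ge1/C$.

For random $V$ and deterministic $Y$, we write $V\prec Y$, or $V=O_\prec(Y)$, if
$$
\|V\|_q\le C_{q,\ep}\,t^\ep\,Y\quad\text{for all }q<\infty,\ \ep>0,
$$
uniformly in $t$ and in all other parameters $(s,\xi,x,b,z)$. By the inequalities of H\"older and Minkowski, such bounds can be multiplied, summed, and integrated. They also survive a maximum over $O(t^C)$ variables. Splitting according to whether $|V_2|\le t^\ep$, we also get
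\begin{equation}\label{eqRule}
V_1\prec t^C,\ \ V_2\prec1\quad\Longrightarrow\quad\|V_1V_2\|_2\le t^\ep\|V_1\|_2+O(t^{-\infty}).
\end{equation}

Set
$$
g(s,y):=p(s,0,y),\qquad N(s):=\dot u(s,0)+\lambda(s)u(s,0),\qquad v(s,x):=\dot u(s,x)+\lambda(t)u(s,x).
$$
For fixed $t$, the function $v$ solves~\eqref{eqHeat}, $|v|\le C|\xi|$, and $v(t,0)=N(t)$. By the definition of $\lambda$,
\begin{equation}\label{eqMeanZero}
\bbE[m(0)N(t)]=0.
\end{equation}
Put $T_z:=0$ for $|z|>t^2$ and, for $|z|\le t^2$,
\begin{equation}\label{eqT}
T_z:=\br{\nabla g(t)}{\Gamma^z}-\lambda(t)\br{g(t)}{u^z(0)},\qquad \Gamma:=\nabla u(0)+\int_0^{t/2}\nabla v(s)\,ds.
\end{equation}
Here and below, a single argument of $g$, $u$, or $v$ is the time.

\begin{theorem}\label{thDecay}
We have
\begin{equation}\label{eqDecay}
v(s,x)\prec\frac{|\xi|}{(1+s)^{\gamma}},\qquad\nabla v(s,b)\prec\frac{|\xi|}{(1+s)^{\gamma+\alpha}},\qquad \lambda(s)-\lambda(t)\prec\frac{|\xi|^2}{(1+s)^{d/2}},
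\end{equation}
\begin{equation}\label{eqResponse}
\Big(\sum_z|N^z(t)-N(t)-T_z|^2\Big)^{1/2}\prec|\xi|\,t^{-\gamma-\alpha}.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem~\ref{thDecay}}

{\bf Step 1.} We begin with bounds for $g$. Let $B$ be the ball of radius $2t^2$ about the origin, and let $\|\cdot\|_B$ be the $\ell^2$ norm over all vertices, or all edges, in $B$. Let $\ell$ be the maximum of $\cR(\tau_x\omega)$ and $\cR(\tau_x\omega^z)$ over $|x|\le3t^2$ and $|z|\le t^2$. Then $\ell\prec1$, and the event $\{\ell>t^{1/4}\}$ has probability $O(t^{-\infty})$. We disregard this event in what follows. This is legitimate because every quantity we estimate is trivially $O_\prec(t^C)$, and is $O_\prec(|\xi|t^C)$ when the asserted bound contains the factor $|\xi|$.

By items 1 and 2 of Proposition~\ref{propKnown}, for each edge $b=\{x,y\}$ in $B$ there is a path $\pi_b$ in $\cC$ from $[x]$ to $[y]$ of length at most $C\ell$. Each edge belongs to at most $C\ell^d$ of these paths. Hence, for a function extended from $\cC$,
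$$
\|f\|_B^2\le C\ell^d\sum m|f|^2,\qquad\|\nabla f\|_B^2\le C\ell^{d+1}\sum c|\nabla f|^2.
$$
By item 3, $\sum m\,g(s)^2=p(2s,0,0)\prec(1+s)^{-d/2}$. On $\ell^2(\cC,m)$, the spectral theorem gives $\|(-L)^{j/2}e^{sL/2}\|\le C(1+s)^{-j/2}$. Consequently, for $j=0,1$,
\begin{equation}\label{eqg}
\|\partial_s^jg(s)\|_B\prec(1+s)^{-d/4-j},\qquad\|\nabla\partial_s^jg(s)\|_B\prec(1+s)^{-\gamma-j}.
\end{equation}
Further, if $f$ does not depend on $z$, then~\eqref{eqSupport} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eqBracket}
\Big(\sum_{|z|\le t^2}|\br f{h_z}|^2\Big)^{1/2}\le C\ell^d\,\|f\|_B\,\max_{|z|\le t^2}\ \max_{|y-z|\le\ell+2}|h_z(y)|,
\end{equation}
where $y$ runs over vertices or edges.

{\bf Step 2.} Let $0\le\beta\le\gamma$. Suppose that, for all admissible $t$ and $\xi$,
\begin{equation}\label{eqHyp}
N(t)\prec|\xi|t^{-\beta}.
\end{equation}
This is true for $\beta=0$. We claim that
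\begin{equation}\label{eqv}
v(s,x)\prec\frac{|\xi|}{(1+s)^{\beta}},\qquad\nabla v(s,b)\prec\frac{|\xi|}{(1+s)^{\beta+\alpha}},\qquad\dot v(s,x)\prec\frac{|\xi|}{(1+s)^{\beta+1}}.
\end{equation}
By stationarity, we may take $x=0$ and $b=b_k$. We have $|v(s,0)|\le|N(s)|+\lambda(s)-\lambda(t)$. If $\beta\le1/2$, we use $\lambda(s)\le C|\xi|^2\le C|\xi|(1+s)^{-1/2}$. If $\beta>1/2$, then~\eqref{eqKey} yields
\begin{equation}\label{eqLambdaDiff}
\lambda(s)-\lambda(t)\le C\int_s^t\bbE_0|N(r/2)|^2dr\prec|\xi|^2(1+s)^{1-2\beta},
\end{equation}
which is at most $C|\xi|(1+s)^{-\beta}$. This proves the first bound in~\eqref{eqv}.

Next, $\nabla v(s,b_k)$ and $\dot v(s,0)$ have the form $\sum_ym(y)J(y)v(s/2,y)$, with
$$
J(y)=p(s/2,e_k,y)-p(s/2,0,y)\qquad\text{and}\qquad J(y)=\dot g(s/2,y),
$$
respectively. In the first case, $\sum m|J|\prec(1+s)^{-\alpha}$ by~\eqref{eqHolder}. In the second case, $\sum m|J|\prec(1+s)^{-1}$: use~\eqref{eqg} and the Cauchy--Schwarz inequality for $|y-[0]|\le\sqrt{1+s}\,\ln^2t$, and~\eqref{eqDavies} for the other $y$. For $|y|\le t^2$, we bound $|v(s/2,y)|$ by its maximum over these $y$. For $|y|>t^2$, we use H\"older's inequality and the bound $\|m(y)J(y)\|_q=O(|y|^{-\infty})$, which follows from~\eqref{eqDavies}. This proves~\eqref{eqv}. The same bounds hold for $v^z$, since $\omega^z$ has the law of $\omega$.

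{\bf Step 3.} We compare $u$ and $u^z$. Equation~\eqref{eqDivForm} for $g$ and its counterpart for $u^z$ give
$$
\frac d{ds}\sum_ym(y)g(t-s,y)u^z(s,y)=\br{\nabla g(t-s)}{\nabla u^z(s)}+\br{g(t-s)}{\dot u^z(s)}.
$$
The sums converge because $u^z$ is bounded and $g$ is summable on $\cC\cup\cC^z$. The function $f_z:={\bf 1}_{\cC}\,(u^z(0)-u(0))$ is supported in $\cC\setminus\cC^z$, and $f_z(y)\prec|\xi|$. Integration over $s$ yields
$$
u^z(t,[0])-u(t,0)=\br{g(t)}{f_z}+\int_0^t\Big(\br{\nabla g(t-s)}{\nabla u^z(s)}+\br{g(t-s)}{\dot u^z(s)}\Big)ds.
$$
We apply $\partial_t+\lambda$ with a constant $\lambda$, and afterwards set $\lambda=\lambda(t)$:
$$
\begin{aligned}
v^z(t,[0])-v(t,0)={}&\br{\dot g(t)+\lambda g(t)}{f_z}+\br{\nabla g(t)}{\nabla u^z(0)}+\br{g(t)}{\dot u^z(0)}\\
&+\int_0^t\Big(\br{\nabla g(t-s)}{\nabla v^z(s)}+\br{g(t-s)}{\dot v^z(s)}\Big)ds.
\end{aligned}
$$
In the last term, we integrate by parts on $[0,t/2]$. Since $\dot u^z(0)-v^z(0)=-\lambda u^z(0)$, we obtain $N^z(t)-N(t)=T_z+R_1+\dots+R_5$ for $|z|\le t^2$, where
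\begin{align*}
R_1&:=v^z(t,0)-v^z(t,[0]),\qquad R_2:=\br{\dot g(t)+\lambda g(t)}{f_z},\\
R_3&:=\int_0^{t/2}\br{\nabla g(t-s)-\nabla g(t)}{\nabla v^z(s)}\,ds,\qquad
R_4:=\int_{t/2}^t\br{\nabla g(t-s)}{\nabla v^z(s)}\,ds,\\
R_5&:=\br{g(t/2)}{v^z(t/2)}+\int_0^{t/2}\br{\dot g(t-s)}{v^z(s)}\,ds+\int_{t/2}^t\br{g(t-s)}{\dot v^z(s)}\,ds.
\end{align*}

{\bf Step 4.} Let $\rho_j$ be the $\ell^2$ norm of $R_j$ over $|z|\le t^2$. The term $R_1$ vanishes unless $[0]\ne[0]^z$, which forces $|z|\le2\ell+2$. It is a sum of at most $d\ell$ values of $\pm\nabla v^z(t)$. Hence $\rho_1\prec|\xi|t^{-\beta-\alpha}$. By~\eqref{eqg}, \eqref{eqBracket}, and~\eqref{eqv},
\begin{align*}
\rho_2&\prec|\xi|t^{-\gamma-1/2},\\
\rho_3&\prec|\xi|t^{-\gamma-1}\int_0^t(1+s)^{1-\beta-\alpha}ds\prec|\xi|\big(t^{-\gamma-1}+t^{1-\gamma-\beta-\alpha}\big),\\
\rho_4&\prec|\xi|t^{-\beta-\alpha}\int_0^t(1+s)^{-\gamma}ds,\\
\rho_5&\prec|\xi|\Big(t^{-d/4-\beta}+t^{-\gamma-1/2}\big(1+t^{1-\beta}\big)+t^{-\beta-1}\int_0^t(1+s)^{-d/4}ds\Big).
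\end{align*}
Since $d\ge2$, $\gamma\ge\max(1,\beta)$, and $\alpha\le1/2$, all of these are $O_\prec(|\xi|t^{-\beta-\alpha})$.

Now let $|z|>t^2$. Outside an event of probability $O(|z|^{-\infty})$, we have $[0]=[0]^z$ and $|[0]|\le|z|/2$. Recall that $N(t)=E_{[0]}v(0,X_t)$, where $v(0,x)=(L+\lambda)e^{i\xi\cdot x}$ is $O(|\xi|)$ and depends only on the conductances at $x$. The walks in $\omega$ and $\omega^z$ can be coupled until they come within distance $2$ of $z$, and their jump rates are at most $2d$. The Poisson tail bound gives $\|N^z(t)-N(t)\|_q=|\xi|\,O(|z|^{-\infty})$. Altogether,
\begin{equation}\label{eqResponseBeta}
\Big(\sum_z|N^z(t)-N(t)-T_z|^2\Big)^{1/2}\prec|\xi|t^{-\beta-\alpha}.
\end{equation}

{\bf Step 5.} By~\eqref{eqv}, $\Gamma(b)\prec|\xi|(1+t^{1-\beta-\alpha})$. Therefore, \eqref{eqg} and~\eqref{eqBracket} give
$$
\Big(\sum_z|T_z|^2\Big)^{1/2}\prec|\xi|t^{-\gamma}\big(1+t^{1-\beta-\alpha}\big)+|\xi|^2t^{-d/4}\le C|\xi|\big(t^{-\gamma}+t^{-\beta-\alpha}\big).
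$$
By~\eqref{eqES} and~\eqref{eqResponseBeta}, the same bound holds for $N(t)-\bbE N(t)$. It holds for $N(t)$ as well, since~\eqref{eqMeanZero} implies $|\bbE N(t)|\le C\|N(t)-\bbE N(t)\|_1$. Thus~\eqref{eqHyp} holds with $\beta$ replaced by $\min(\beta+\alpha,\gamma)$. After finitely many repetitions we reach $\beta=\gamma$. Then \eqref{eqv}, \eqref{eqLambdaDiff}, and~\eqref{eqResponseBeta} are the assertions of the theorem.\qed

\section{Preliminary asymptotics of the quenched Green function}\label{secPrelim}

We first integrate~\eqref{eqDecay} in time. This produces the gradient $\Psi$ of the harmonic coordinates and the leading term of $u_\xi$. Let $M(t,x):=E_{[x]}X_t$. Divide~\eqref{eqDecay} with $s=t$ by $|\xi|$ and let $\xi\to0$ along a ray. By Fatou's lemma,
\begin{equation}\label{eqM}
\dot M(t,x)\prec t^{-\gamma},\qquad\nabla\dot M(t,b)\prec t^{-\gamma-\alpha}.
\end{equation}
Since $\gamma\ge1$, the following limit exists in every $L^q(\bbP)$, $q<\infty$:
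\begin{equation}\label{eqPsi}
\Psi(b):=\lim_{t\to\infty}\nabla M(t,b)\in\bbR^d,\qquad\nabla M(t,b)-\Psi(b)\prec t^{-\alpha}.
\end{equation}
The field $\Psi$ is stationary. Like $\nabla M(t,b)$, the value $\Psi(b)$ on $b=\{x,x+e_k\}$ is the signed sum of the values along any path in $\cC$ from $[x]$ to $[x+e_k]$.

\begin{lemma}\label{lWaves}
There is $D>0$ such that
\begin{equation}\label{eqD}
\theta^{-1}\sum_k\bbE\big[c(b_k)(\xi\cdot\Psi(b_k))^2\big]=D|\xi|^2,\quad\xi\in\bbR^d,
\end{equation}
and the following hold with $\bar u(t,x):=e^{i\xi\cdot x-Dt|\xi|^2}$.
\begin{enumerate}
\item If $t|\xi|^2\le K$, then $\lambda(t)=D|\xi|^2(1+O(t^{-\delta}))$, $F(t)=e^{-Dt|\xi|^2}+O(t^{-\delta})$, and
\begin{equation}\label{eqGamma}
\Gamma(b)=ie^{i\xi\cdot b}\,\xi\cdot\Psi(b)+O_\prec(|\xi|t^{-\delta}).
\end{equation}
\item For all $t\ge2$ and all $\xi\in\bbR^d$,
\begin{align*}
\big\|m(x)\big(u(t,x)-\bar u(t,x)\big)\big\|_2&\le C(t^{-1}+|\xi|^2)^\delta,\\
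\big\|c(b)\big(\nabla u(t,b)-\Psi(b)\cdot\partial\bar u(t,b)\big)\big\|_2&\le C|\xi|(t^{-1}+|\xi|^2)^\delta.
\end{align*}
\end{enumerate}
\end{lemma}
\proof By stationarity, we take $x=0$ and $b=b_k$.

{\bf Step 1.} Let $t|\xi|^2\le K$ and $\lambda=\lambda(t)$. We have $\partial_s(e^{\lambda s}u)=e^{\lambda s}v$. At the time $s_0=t^{1/8}$, Taylor's formula and the bound on the jump rates give
$$
\nabla u(s_0,b)=i\xi\cdot\nabla M(s_0,b)+O_\prec(|\xi|^2s_0^2),
$$
while $e^{\lambda s_0}=1+O(t^{-7/8})$. We integrate the first bound in~\eqref{eqDecay} from $0$ and the second from $s_0$, and use~\eqref{eqPsi}. For $t/2\le s\le t$, this gives
\begin{equation}\label{eqWave}
e^{\lambda s}u(s,0)=1+O_\prec(|\xi|),\qquad e^{\lambda s}\nabla u(s,b)=i\xi\cdot\Psi(b)+O_\prec(|\xi|t^{-\alpha/8}).
\end{equation}
Formula~\eqref{eqGamma} follows, because
$$
e^{\lambda t/2}\nabla u(t/2,b)-\Gamma(b)=\int_0^{t/2}(e^{\lambda s}-1)\nabla v(s,b)\,ds\prec|\xi|t^{-\alpha}.
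$$

By~\eqref{eqWave}, $F(t)=e^{-\lambda t}(1+O(t^{-\delta}))$. By~\eqref{eqEnergy} and~\eqref{eqWave}, $\lambda=-\dot F(t)/F(t)$ equals the left-hand side of~\eqref{eqD} up to $O(|\xi|^2t^{-\delta})$. This quadratic form is thus the limit of $t\lambda(t,\xi/\sqrt t)$. It is therefore invariant under the symmetries of the cube, and so equals $D|\xi|^2$ with $D\ge0$. If $D=0$, then $\Psi$ vanishes on the edges with $c>0$, and hence on all edges. This is impossible: $M(t,x)-x$ is stationary, so $\bbE\Psi(b_k)=e_k$. Item 1 is proved. Together with~\eqref{eqWave}, it gives item 2 for $t|\xi|^2\le2$.

{\bf Step 2.} Item 2 is trivial for $|\xi|^2\ge1/2$. In the remaining case, write $t=js$ with an integer $j$ and $1\le s|\xi|^2\le2$. Put $S:=e^{sL_\xi}$, $\vartheta:=e^{-Ds|\xi|^2}\le e^{-D}$, and $f:=S1-\vartheta$. By Step 1, the norm of $f$ in $L^2(\bbP_0)$ is at most $C|\xi|^{2\delta}$. We have
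$$
u(t,0)=S^j1=\vartheta^{j-1}S1+\sum_{n=1}^{j-1}\vartheta^{j-1-n}S^nf.
$$
The first term is described by Step 1 at time $s$. For $n\ge1$, the norm of $S^nf$ is at most $\|f\|$, and by the spectral theorem the form~\eqref{eqForm} (with $\eta=0$) on $S^nf$ is at most $s^{-1}\|f\|^2\le|\xi|^2\|f\|^2$. Summing the geometric series proves item 2.
\endproof

We now recover the Green function from the solutions $u_\xi$ by a Fourier integral. Let
$$
H(t,x):=\frac{e^{-|x|^2/(4Dt)}}{\theta\,(4\pi Dt)^{d/2}}=\frac1{\theta(2\pi)^d}\int_{\bbR^d}e^{i\xi\cdot x-Dt|\xi|^2}d\xi.
$$

\begin{lemma}\label{lGreen}
We have
$$
\bbE\|g(t)-H(t)\|_B^2\le Ct^{-d/2-\delta},\qquad\bbE\|\nabla g(t)-\Psi\cdot\partial H(t)\|_B^2\le Ct^{-2\gamma-\delta}.
$$
\end{lemma}
\proof {\bf Step 1.} Let $s:=t^{1-\delta_1}$ with a small $\delta_1>0$. Let $h$ solve~\eqref{eqHeat} with the initial data $H(s,\cdot)$:
\begin{equation}\label{eqh}
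h(r,y)=\sum_xm(x)H(s,x)p(r,x,y)=\frac1{\theta(2\pi)^d}\int_{\bbR^d}e^{-Ds|\xi|^2}u_\xi(r,y)\,d\xi.
\end{equation}
The mass $V:=\sum_xm(x)H(s,x)$ has mean $1+O(t^{-\infty})$. By~\eqref{eqSupport}, $\|m(x)-m^z(x)\|_q$ decays faster than any power of $|x-z|$. So~\eqref{eqES} and Young's inequality give $V-1\prec s^{-d/4}$. Together with~\eqref{eqHolder}, this yields
$$
\sum m\,|g(t/2)-h(t/2)|\prec(s/t)^\alpha+s^{-d/4}.
$$
We also have $\sup_yp(t/2,x,y)\prec t^{-d/2}$. For $|x-y|\le t$, this follows from $p(r,x,y)^2\le p(r,x,x)p(r,y,y)$, and for the other $y\in\cC$ from~\eqref{eqDavies}. Hence $\sup|g(t/2)-h(t/2)|\prec t^{-d/2}$, and $\sum m|g(t/2)-h(t/2)|^2\prec t^{-d/2-\delta_2}$, where $\delta_2>0$ depends on $\delta_1$. Applying $e^{tL/2}$, we get
$$
\sum m\,|g(t)-h(t)|^2+t\sum c\,|\nabla g(t)-\nabla h(t)|^2\prec t^{-d/2-\delta_2}.
$$

{\bf Step 2.} We insert item 2 of Lemma~\ref{lWaves} into~\eqref{eqh} and substitute $\xi=k/\sqrt s$. Uniformly in $y$ and $b$,
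$$
\big\|m(y)\big(h(t,y)-H(t+s,y)\big)\big\|_2+\sqrt s\,\big\|c(b)\big(\nabla h(t,b)-\Psi(b)\cdot\partial H(t+s,b)\big)\big\|_2\le Cs^{-d/2-\delta},
$$
where $\delta$ does not depend on $\delta_1$. We sum the squares over the ball of radius $\sqrt t\ln^2t$, and choose $\delta_1$ so small that a power of $t$ is still gained. The complement of this ball contributes $O(t^{-\infty})$, since $h(t,y)\le Ce^{-|y|/\sqrt{1+t}}$ on $\cC$ by~\eqref{eqDavies}. Replacing $H(t+s)$ by $H(t)$ causes a relative error $O(s/t)$ in the $\ell^2$ norms. With Step 1, this proves both assertions for the sums over the vertices with $m>0$ and the edges with $c>0$.

{\bf Step 3.} For an arbitrary edge $b$ in $B$, write $\nabla g(t,b)$ and $\Psi(b)$ as sums over the edges $b'$ of $\pi_b$. Replacing $\partial H(t,b)$ by $\partial H(t,b')$ in each term gives an error $O_\prec(t^{-\gamma-1/2})$ in $\|\cdot\|_B$. The remaining sum is bounded by Step 2 up to a factor $\ell^C$, which is harmless by~\eqref{eqRule}. Vertices are treated in the same way, using $g(t,y)=g(t,[y])$.
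\endproof

\section{Asymptotics of the averaged Green function}\label{secMain}

\subsection{Formulation of the results}

For $z\in I$, define a real $d\times d$ matrix and a real number by
\begin{equation}\label{eqZY}
Z_z:=\sum_b(c-c^z)(b)\,\Psi(b)\Psi^z(b)^T,\qquad Y_z:=\sum_y(m-m^z)(y).
\end{equation}
By~\eqref{eqSupport}, they have finite moments of all orders. Let $I_0:=\{b_1,\dots,b_d\}$ in case (B) and $I_0:=\{0\}$ in case (S). With the Hilbert--Schmidt norm on matrices, set
\begin{equation}\label{eqQ}
Q_c:=\frac1{d\,\theta^2D^2}\sum_{z\in I_0}\bbE\big|\bbE[Z_z|\cF_z]\big|^2,\qquad Q_m:=\frac1{\theta^2}\sum_{z\in I_0}\bbE\big|\bbE[Y_z|\cF_z]\big|^2.
\end{equation}

\begin{remark}
Polarizing~\eqref{eqMart} and using stationarity gives $Q_m=\theta^{-2}\sum_x{\rm Cov}(m(0),m(x))$.
\end{remark}

The next lemma is proved in Appendix~\ref{appPositive}.

\begin{lemma}\label{lPositive}
$Q_c>0$.
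\end{lemma}

\begin{theorem}\label{thMain}
Let Condition~$\ref{condModel}$ hold, and let $D$ and $\Phi$ be given by~\eqref{eqD}, \eqref{eqPhi}, and~\eqref{eqQ}. There is $\delta>0$ such that, for every $K>0$ and every multi-index $\nu$,
\begin{equation}\label{eqMain}
\frac{\partial^2\ln F(t,\xi)}{\partial t^2}=\frac{\Phi(Dt|\xi|^2)}{t^2(4\pi Dt)^{d/2}}+r(t,\xi),\qquad|\partial_\xi^\nu r(t,\xi)|\le C_{K,\nu}\,t^{(|\nu|-d)/2-2-\delta},
\end{equation}
whenever $t\ge2$ and $t|\xi|^2\le K$.
\end{theorem}

\begin{corollary}\label{corBurnett}
The odd cumulants vanish, and the even ones satisfy~\eqref{eqCumulants}. In particular, the velocity autocorrelation function is
$$
\frac{\ddot\kappa_2(t)}2=-\frac{2\pi D^2Q_c}{(4\pi Dt)^{d/2+1}}\big(1+O(t^{-\delta})\big).
$$
The ratio $\kappa_{2n}(t)/t$ has a finite limit if and only if $2n<d+2$.
\end{corollary}
\proof Compare the Taylor coefficients at $\xi=0$ in~\eqref{eqMain}. By Lemma~\ref{lPositive}, all $\Phi_n$ are positive. If $2n<d+2$, then $\ddot\kappa_{2n}$ is integrable. Otherwise, $(-1)^n\dot\kappa_{2n}(t)\to+\infty$.
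\endproof

To state the expansion of $\ln F$ itself, put
$$
W(t,\xi):=\frac1{(4\pi Dt)^{d/2}}\sum_{n\ge1}\Phi_n\,l_n(t)\,(Dt|\xi|^2)^n,\qquad
l_n(t):=\begin{cases}-\ln t&\text{if }2n=d,\\ \ln t&\text{if }2n=d+2,\\ \dfrac4{(2n-d)(2n-d-2)}&\text{otherwise.}\end{cases}
$$

\begin{theorem}\label{thExpansion}
There are even polynomials $\cP_1$, with terms of degrees between $4$ and $d+2$, and $\cP_0$, with terms of degrees between $2$ and $d$, such that, for every $K>0$,
$$
\ln F(t,\xi)=-Dt|\xi|^2+t\,\cP_1(\xi)+\cP_0(\xi)+W(t,\xi)+O\big(t^{-d/2-\delta}\big)
$$
uniformly for $t\ge2$ and $t|\xi|^2\le K$.
\end{theorem}

For $\xi=k/\sqrt t$, the first three terms generate an expansion of the kind obtained in~\cite{Gur}, whose coefficients are polynomials in $k$ times $e^{-D|k|^2}$. The term $W$ enters at the order $t^{-d/2}$. It is not a polynomial in $k$, and it contains $\ln t$ if $d$ is even.

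\subsection{Proof of Theorem~\ref{thMain}}

Write $N=N(t)$ and $\sigma:=|\xi|t^{-\gamma}$. Note that $|\xi|^2t^{-d/4}\le C\sigma$.

{\bf Step 1.} We show that
\begin{equation}\label{eqLinear}
N^z-N=e^{i\xi\cdot z}\Big(i\,\partial H(t,z)\cdot Z_z\xi-D|\xi|^2H(t,z)Y_z\Big)+\hat r_z,\qquad\sum_z\bbE|\hat r_z|^2\le C\sigma^2t^{-\delta}.
\end{equation}
By~\eqref{eqResponse}, we may replace $N^z-N$ by $T_z$. For $|z|>t^2$, the main term in~\eqref{eqLinear} is negligible. For $|z|\le t^2$, we make three substitutions in~\eqref{eqT}, and estimate each error by~\eqref{eqBracket}.

First, we replace $\Gamma^z(b)$ by $ie^{i\xi\cdot z}\xi\cdot\Psi^z(b)$ and $\lambda(t)u^z(0,y)$ by $D|\xi|^2e^{i\xi\cdot z}$. By Lemma~\ref{lWaves}, within distance $\ell+2$ of $z$ the errors are $O_\prec(|\xi|t^{-\delta})$ and $O_\prec(|\xi|^2t^{-\delta})$. By~\eqref{eqg}, they contribute $O_\prec(\sigma t^{-\delta})$ to the $\ell^2$ norm over $z$.

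Second, we replace $\nabla g(t,b)$ by $\Psi(b)\cdot\partial H(t,b)$ and $g(t,y)$ by $H(t,y)$. By Lemma~\ref{lGreen} and~\eqref{eqRule}, the $\ell^2$ norm of the error is $O(\sigma t^{-\delta})$ in $L^2(\bbP)$.

Third, we evaluate $\partial H$ and $H$ at $z$ instead of $b$ and $y$. This costs $O_\prec(\sigma t^{-1/2})$, and~\eqref{eqLinear} follows.

{\bf Step 2.} We insert~\eqref{eqLinear} into~\eqref{eqMart}. The first term in the parentheses in~\eqref{eqLinear} is imaginary and the second is real, so there is no cross term. The laws of $\bbE[Z_z|\cF_z]$ and $\bbE[Y_z|\cF_z]$ are invariant under integer translations of $z$. The sum over each class $z+\bbZ^d$, $z\in I_0$, is therefore a combination of Riemann sums for the integrals
$$
\int_{\bbR^d}H^2dx=\frac1{\theta^2(8\pi Dt)^{d/2}},\qquad\int_{\bbR^d}\partial_jH\,\partial_kH\,dx=\frac{\delta_{jk}}{4Dt\,\theta^2(8\pi Dt)^{d/2}}.
$$
With $\tilde N:=N-\bbE N$ and $\cQ(\xi):=\theta^{-2}\sum_{z\in I_0}\bbE|\bbE[Z_z|\cF_z]\xi|^2$, we obtain
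\begin{equation}\label{eqVar}
\bbE|\tilde N|^2=\frac1{(8\pi Dt)^{d/2}}\left(\frac{\cQ(\xi)}{4Dt}+Q_mD^2|\xi|^4\right)+O(\sigma^2t^{-\delta}).
\end{equation}

{\bf Step 3.} We pass from $\bbE$ to $\bbE_0$. Let $t$ be large and $R:=t^{1/4}$. Let $N_R$ be the conditional expectation of $\tilde N$ given $(\omega_z)_{|z|>R}$. By~\eqref{eqES} with $q=2$, applied conditionally, and by~\eqref{eqLinear},
$$
\bbE|\tilde N-N_R|^2\le C\sum_{|z|\le R}\bbE|N^z-N|^2\le CR^d|\xi|^2t^{-d-1}+C\sigma^2t^{-\delta}\le C\sigma^2t^{-\delta}.
$$
Let $m_R$ equal $w(0)$ if the cluster of $0$ leaves the ball of radius $R/2$, and $0$ otherwise. Then $m_R$ is independent of $N_R$, and $\bbP(m_R\ne m(0))=O(t^{-\infty})$. Since $|\tilde N|\le C|\xi|$ and $\|\tilde N\|_2\le C\sigma$, it follows that
$$
\bbE_0|\tilde N|^2=\bbE|\tilde N|^2+O(\sigma^2t^{-\delta}),\qquad\bbE_0\tilde N=O(\sigma t^{-\delta}).
$$
By~\eqref{eqMeanZero}, $N=\tilde N-\bbE_0\tilde N$. Hence $\bbE_0|N|^2$ also has the asymptotics~\eqref{eqVar}.

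{\bf Step 4.} By~\eqref{eqDecay}, with $2t$ and $2K$ in place of $t$ and $K$,
$$
\lambda(t)-\lambda(2t)\prec|\xi|^2t^{-d/2}\le C\sigma t^{-d/4}.
$$
So the minimum in~\eqref{eqKey} equals $\bbE_0|N|^2+O(\sigma^2t^{-\delta})$. We divide by $F(2t)=e^{-2Dt|\xi|^2}+O(t^{-\delta})$, rename $2t$ as $t$, and use $\sigma^2\le Kt^{-d/2-2}$. For bounded $k$, this gives
\begin{equation}\label{eqScaled}
t^{d/2+2}\,(\partial_t^2\ln F)\Big(t,\frac k{\sqrt t}\Big)=\frac{e^{D|k|^2}}{(4\pi D)^{d/2}}\left(\frac{\cQ(k)}{2D}+Q_mD^2|k|^4\right)+O(t^{-\delta}).
\end{equation}
The left-hand side is invariant under the symmetries of the cube, and hence so is the quadratic form $\cQ$. Taking its trace, we find $\cQ(k)=Q_cD^2|k|^2$. This proves~\eqref{eqMain} for $\nu=0$.

Let $f(k)$ be the error term in~\eqref{eqScaled}. By item 2 of Lemma~\ref{lSymbol} and the lower bound for $F$, we have $\|f\|_{C^J}\le C_Jt^{d/2}$ on the ball $|k|^2\le K$ for every $J$. The interpolation inequality
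$$
\sup|\partial^\nu f|\le C\,(\sup|f|)^{1-|\nu|/J}\,\|f\|_{C^J}^{|\nu|/J}
$$
with $J$ large gives $\partial^\nu f=O(t^{-\delta/2})$ for every $\nu$. This is~\eqref{eqMain} with $\delta/2$ in place of $\delta$.\qed

\subsection{Proof of Theorem~\ref{thExpansion}}

As in~\cite[Sections~4 and~5]{Gur}, we integrate in time and identify the leading constant by a passage to the limit. We have $\partial_t^2(t^{n-d/2}l_n(t))=t^{n-d/2-2}$. Hence $U:=\ln F-W$ satisfies $\partial_t^2U=r$. Write Taylor's formula at $\xi=0$ as
$$
U(t,\xi)=\sum_{|\nu|\le d+2}U_\nu(t)\xi^\nu+\hat U(t,\xi).
$$
Only even $|\nu|\ge2$ occur. By~\eqref{eqMain}, $\partial_s^2\hat U(s,\xi)=O(|\xi|^{d+3}s^{-1/2-\delta})$ for $2\le s\le t$. At $s=2$, both $\hat U$ and $\partial_s\hat U$ are $O(|\xi|^{d+3})$. Since $\delta<1/2$, we get
$$
\hat U(t,\xi)=O(|\xi|^{d+3}t^{3/2-\delta})=O(t^{-d/2-\delta}).
$$
Next, $\ddot U_\nu(t)=O(t^{(|\nu|-d)/2-2-\delta})$ is integrable at infinity, and it can be integrated twice from infinity if $|\nu|\le d$. Therefore,
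\begin{equation}\label{eqUnu}
U_\nu(t)=p_{1\nu}t+p_{0\nu}+O\big(t^{(|\nu|-d)/2-\delta}\big)
\end{equation}
with constants $p_{1\nu}$ and $p_{0\nu}$, where $p_{0\nu}=0$ for $|\nu|>d$. After multiplication by $\xi^\nu$, the error is $O(t^{-d/2-\delta})$. Finally, put $\xi=k/\sqrt t$ and let $t\to\infty$. Lemma~\ref{lWaves} shows that $\sum_{|\nu|=2}p_{1\nu}k^\nu=-D|k|^2$.\qed

\section{Mean square displacement and the planar case}\label{secExample}

Formula~\eqref{eqUnu} with $|\nu|=2$ gives, with a constant $C_0$ depending on the model,
$$
\bbE_0E_0|X_t|^2=\begin{cases}
4Dt+\dfrac{Q_c}{2\pi}\ln t+C_0+O(t^{-\delta})&\text{if }d=2,\\[3mm]
2dDt+C_0-\dfrac{4DQ_c}{(d-2)(4\pi D)^{d/2}}\,t^{1-d/2}+O(t^{1-d/2-\delta})&\text{if }d\ge3.
\end{cases}
$$
Letting $\xi\to0$ in~\eqref{eqKey}, we also find
$$
\bbE_0|\dot M(t,0)|^2=-\frac d2\,\ddot\kappa_2(2t)=\frac{2\pi dD^2Q_c}{(8\pi Dt)^{d/2+1}}\big(1+O(t^{-\delta})\big).
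$$
The left-hand side is the variance of the local drift evolved by the environment process. This is the quantity bounded from above in~\cite{GNO} for uniformly elliptic conductances.

Let $d=2$. Then the diffusion coefficient is the only finite Burnett coefficient. For instance,
$$
\kappa_4(t)=\frac{3D(Q_c+2Q_m)}{\pi}\,t\ln t+O(t).
$$
By Theorem~\ref{thExpansion}, locally uniformly in $k$,
$$
F\Big(t,\frac k{\sqrt t}\Big)=e^{-D|k|^2}\left(1+\frac{\ln t}{8\pi t}\Big((Q_c+2Q_m)D|k|^4-Q_c|k|^2\Big)+O\Big(\frac1t\Big)\right).
$$
Thus the averaged characteristic function of a walk on a planar percolation cluster converges to the Gaussian one at the exact rate $t^{-1}\ln t$. On the full lattice, the rate is $t^{-1}$.

\appendix

\section{Proof of Lemma~\ref{lPositive} (Positivity)}\label{appPositive}

A subscript $1$ denotes the first coordinate. Fix $z\in I$, and let $Z:=\br{\Psi_1}{\Psi_1^z}$ be the $(1,1)$ entry of $Z_z$.

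{\bf Step 1.} We prove that, almost surely,
\begin{equation}\label{eqMonotone}
Z\ge\sum_b(c-c^z)\,\Psi_1^2+\sum_bc^z\,(\Psi_1^z-\Psi_1)^2.
\end{equation}
For $0<\mu<1$, put
$$
\chi(x):=\mu\int_0^\infty e^{-\mu s}M_1(s,x)\,ds,\qquad\phi(x):=\chi(x)-x_1=[x]_1-x_1+\int_0^\infty e^{-\mu s}\dot M_1(s,x)\,ds.
$$
Then $\mu m\phi+\nabla^*(c\nabla\chi)=0$. By~\eqref{eqM} and~\eqref{eqPsi}, $\|\phi(x)\|_q\le C\mu^{-1/4}$, and $\nabla\chi(b)\to\Psi_1(b)$ in every $L^q(\bbP)$ as $\mu\to0$. The difference $\psi:=\chi^z-\chi=\phi^z-\phi$ satisfies
$$
\mu m^z\psi+\nabla^*(c^z\nabla\psi)=\mu(m-m^z)\phi+\nabla^*\big((c-c^z)\nabla\chi\big).
$$
For fixed $\mu$, it decays exponentially on $\cC\cup\cC^z$. Indeed, $\dot M_1(s,x)$ is the expectation of the bounded local drift at $X_s$, and the two walks from $x\in\cC\cap\cC^z$ can be coupled until they approach $z$. We may thus multiply the equation by $\psi$ and sum:
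$$
\sum_bc^z|\nabla\psi|^2\le\mu\br\phi\psi+\br{\nabla\chi}{\nabla\psi}.
$$
By~\eqref{eqSupport} and H\"older's inequality, the right-hand side tends to $\br{\Psi_1}{\Psi_1^z-\Psi_1}$ in $L^1(\bbP)$ as $\mu\to0$. Fatou's lemma along an almost surely convergent subsequence gives~\eqref{eqMonotone}.

{\bf Step 2.} Suppose that $Q_c=0$. Then $\bbE[Z|\cF_z]=0$, and so $\bbE[Z\omega_z]=0$. The exchange of $\omega_z$ and $\omega_z'$ preserves the law and changes the sign of $Z$. Hence
$$
0=\bbE[Z(\omega_z-\omega_z')]=2\,\bbE\big[Z(\omega_z-\omega_z'){\bf 1}_{\omega_z>\omega_z'}\big].
$$
On the event $\{\omega_z>\omega'_z\}$, we have $c\ge c^z$. So every term on the right-hand side of~\eqref{eqMonotone} is nonnegative there, and must vanish almost surely.

Let $b$ be attached to $z$. On this event, $c(b)>0$ implies $c(b)>c^z(b)$. The first sum in~\eqref{eqMonotone} therefore gives $c(b)\Psi_1(b)=0$, and the second then gives $c^z(b)\Psi_1^z(b)=0$. Exchanging $\omega_z$ and $\omega_z'$ in the latter equality, we conclude that $c(b)\Psi_1(b)=0$ almost surely on $\{\omega_z\ne\omega'_z\}$. Given $\omega$, this event has positive probability, because $\omega_z'$ is not constant. Thus $c(b)\Psi_1(b)=0$ almost surely. Every edge is attached to some $z$, so~\eqref{eqD} gives $D=0$. This contradicts Lemma~\ref{lWaves}.\qed

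\end{document}
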